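\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bB}{\mathbf B}
\newcommand{\sa}{\mathsf a}
\newcommand{\su}{\mathsf u}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Lattice points in convex bodies of finite type]{Lattice points in convex bodies of finite type in several dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the lattice point remainder for dilates $R\Omega$ of a smooth convex body $\Omega\subset\R^d$ whose curvature may vanish, assuming only that tangent lines have contact of order at most $k$. We show that Randol's bound for the $\ell^k$ ball holds for every such body, in every dimension; this is sharp when $k\ge d+1$. If $d\ge 28$, or if $4\le k\le d-6$, we obtain the best possible bound $O(R^{(d-1)(1-1/k)}+R^{d-2})$. The optimal exponent is thereby determined for all but finitely many pairs $(d,k)$. The proofs decompose the boundary according to the singular values of the Hessian, following an idea used by Greenleaf, Pramanik and Tang for oscillatory integral operators.
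\end{abstract}

\maketitle

\section{Introduction}

Consider a compact convex body $\Omega\subset\R^d$ with $C^\infty$ boundary, and its lattice point remainder
\begin{equation}
\cE(R)=\sup_{z\in\R^d}\bigl|\#\bigl(R\Omega\cap(\Z^d+z)\bigr)-R^d\vol\Omega\bigr|,
\end{equation}
where $R$ is a large parameter. (The classical results quoted below are usually stated for $z=0$.) We write $n=d-1$ throughout. If the Gaussian curvature of $\partial\Omega$ never vanishes, the remainder is $O(R^{d-2+2/(d+1)})$ by a theorem of Hlawka \cite{hlawka}. The exponent was lowered by Kr\"atzel and Nowak \cite{kn}, M\"uller \cite{muller} and Guo \cite{guo12}. The conjectured bound for $d\ge5$ is $O(R^{d-2})$, which was proved for ellipsoids by Bentkus and G\"otze \cite{bg} and G\"otze \cite{gotze}. See \cite{ikkn} for a survey.

Our subject is what happens when the curvature is allowed to vanish. We say that $\Omega$ has \emph{type at most $k$} if no line has contact of order greater than $k$ with $\partial\Omega$. Orders of contact are even, by convexity, and \emph{$k$ will always be an even integer, $k\ge4$}. Every convex body with real analytic boundary has finite type. The two basic results on flat points are the following \cite{randol,cdv}.

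\begin{theorema}[Randol]
For $\Omega=\{x_1^k+\dots+x_d^k\le1\}$ the remainder is
\[O\bigl(R^{(d-1)(1-1/k)}+R^{d-2+2/(d+1)}\bigr).\]
\end{theorema}

\begin{theoremb}[Colin de Verdi\`ere]
If $d=2$, the remainder is $O(R^{1-1/k})$ for every $\Omega$ of type at most $k$.
\end{theoremb}

Thus in the plane no body of type $k$ is worse than the $\ell^k$ ball. For $d\ge3$ the zero set of the curvature can be complicated, and the corresponding problem has, to our knowledge, remained open. Kr\"atzel \cite{kratzel} and Peter \cite{peter} studied three-dimensional bodies under assumptions on this zero set. Randol's bound is known for certain model domains built from sums of powers \cite{guo17,gw}. For general bodies of finite type, Iosevich, Sawyer and Seeger \cite{iss} obtained estimates that are sharp for some very flat boundaries, and Guo \cite{guo15} treated almost every rotation.

We begin with an estimate that holds in all dimensions. For $p\in\partial\Omega$ and $1\le j\le n$, let $a_j(p)$ be the least $a$ such that the tangent space at $p$ has a $j$-dimensional subspace in which every line through $p$ has contact of order at most $a$. The numbers $2\le a_1(p)\le\dots\le a_n(p)$ form the \emph{multitype} at $p$ (cf.\ \cite{schulz,iss}). Put
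\[
\nu_r=\min_{p\in\partial\Omega}\ \sum_{j>r}\frac1{a_j(p)},\qquad 0\le r\le n-1.
\]

\begin{thm}\label{thm1}
Let $\Omega$ be of finite type, $d\ge2$. Suppose that $0<\theta\le\min(\nu_0,\frac n{n+2})$ and
\begin{equation}\label{cond}
\theta<\frac r2(1-\theta)+(1+\theta)\nu_r,\qquad 1\le r\le n-1.
\end{equation}
Then $\cE(R)\le CR^{d-1-\theta}$.
\end{thm}

For example, one may take $\theta=\nu_0$ whenever $\nu_0\le1/3$. Another consequence is that Theorem A requires no special structure:

\begin{thm}\label{thm2}
If $\Omega\subset\R^d$ has type at most $k$, then
\[\cE(R)\le C\bigl(R^{(d-1)(1-1/k)}+R^{d-2+2/(d+1)}\bigr).\]
\end{thm}

This is optimal for $k\ge d+1$. For $k\le d$ the second term is the larger one, and to remove it one must find cancellation between the terms of the Poisson summation formula. Our main result does this.

\begin{thm}\label{thm3}
Let $\Omega\subset\R^d$ have type at most $k$. If $d\ge28$, or $k\le d-6$, or $k\ge d+1$, then
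\begin{equation}\label{main}
\cE(R)\le C\bigl(R^{(d-1)(1-1/k)}+R^{d-2}\bigr).
\end{equation}
\end{thm}

\noindent{\em Remarks.}
\begin{enumerate}
\item The bound \eqref{main} is best possible in the class of bodies of type at most $k$; see \S3.
\item The pairs not covered are those with $d\le27$ and $d-5\le k\le d$. For these we do not determine the optimal exponent.
\item Nothing is assumed about the set of flat points or the normals there. The theorems apply, for instance, to any body $\{F\le1\}$ with $F$ a convex real polynomial of degree $k$ and $\min F<1$. Bodies without flat points have type at most $4$, so they are included in Thm.~\ref{thm3} when $d\ge10$.
\end{enumerate}

The plan of the proofs is taken from the work of Greenleaf, Pramanik and Tang \cite{gpt} on oscillatory integral operators, which builds on that of Phong and Stein \cite{ps}. There the degenerate region is cut up according to the dyadic sizes of the singular values of a Hessian, and then into boxes on which the Hessian is essentially constant. It is also shown there that, when the desired decay is small compared with the dimension, it suffices to use oscillation in the variables of one nonsingular minor, and the size of the support in the others. Here the minors have order $6$ or $11$. The size estimates come from the quantitative Sard theorem of Yomdin \cite{yomdin} and the geometry of caps due to Bruna, Nagel and Wainger \cite{bnw}. The oscillatory estimate adapts the methods developed for quadratic forms by Eskin, Margulis and Mozes \cite{emm}, G\"otze \cite{gotze}, and Buterus, G\"otze, Hille and Margulis \cite{bghm}.

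We write $e(s)=e^{2\pi is}$. The notation $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. Constants may depend on $\Omega$ and on the small number $\epsilon>0$, but not on $R$ or $z$.

\section{Bodies of large type}

\subsection{Reduction to exponential sums}
Near a point $p\in\partial\Omega$, after permuting and reflecting coordinates, $\Omega$ is given by $x_d\ge f(y)$, $y\in\R^n$, with $f$ convex. Let $B_j$ be the open ball of radius $j\varrho_0$ about the projection of $p$. We take $\varrho_0$ small, so that $f$ is smooth on $\overline{B_6}$, and write $a_j=a_j(p)$. We use a finite smooth partition of unity by nonnegative functions. Each is supported either in the interior of $\Omega$ or in such a neighborhood, over $B_1$. The interior pieces contribute $O(1)$ to $\cE(R)$, by Poisson summation.

Let $\chi$ be a boundary piece, and put $w(y)=\chi(y,f(y))$, $z=(z',z_d)$ and $\psi(s)=s-\lfloor s\rfloor-\frac12$. For $x\in\Z^n+z'$, the Euler--Maclaurin formula gives
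\[
\sum_{\substack{s\in\Z+z_d\\ s\ge Rf(x/R)}}\chi\Bigl(\frac xR,\frac sR\Bigr)
=R\int_{f(x/R)}^\infty\chi\Bigl(\frac xR,s\Bigr)ds-w\Bigl(\frac xR\Bigr)\psi\Bigl(z_d-Rf\Bigl(\frac xR\Bigr)\Bigr)+O\Bigl(\frac1R\Bigr).
\]
After summing in $x$, the first term gives the volume term up to $O(1)$, and the last gives $O(R^{n-1})$.

Fix an even Schwartz function $\zeta\ge0$ of integral one with $\supp\hat\zeta\subset(-\frac12,\frac12)$. Let $\zeta^*$ be a large multiple of the convolution of $\zeta$ with $s\mapsto\int_{|v|\ge|s|-1}\zeta$, so that $\zeta^*(s)\ge\int_{|v|\ge|s|}\zeta$. Then $\psi$ lies between the two functions
\[
\psi*\bigl(M_0\zeta(M_0\,\cdot)\bigr)(s)\pm\sum_{l\in\Z}\zeta^*(M_0(s-l)).
\]
These are trigonometric polynomials of degree less than $M_0/2$ with mean $O(1/M_0)$. We split their frequencies smoothly into dyadic blocks. Since $w\ge0$, we find that for $1\le M_0\le R$ the piece $\chi$ contributes to $\cE(R)$ at most
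\begin{equation}\label{reduce}
CR^n\Bigl(\frac1{M_0}+\sum_{\substack{1\le M\le M_0\\ M\text{ dyadic}}}\cS(M,w)\Bigr),
\end{equation}
where
\[
\cS(M,w)=\sup_{z,\omega}\frac1{MR^n}\Bigl|\sum_{m\in\Z}\ \sum_{x\in\Z^n+z'}\omega\Bigl(\frac mM\Bigr)w\Bigl(\frac xR\Bigr)e\Bigl(mRf\Bigl(\frac xR\Bigr)-mz_d\Bigr)\Bigr|
\]
and $\omega$ ranges over a fixed bounded subset of $C_0^\infty([\frac12,2])$. From now on
\[\lambda=MR,\qquad t=M/R\le1,\]
and $\sigma_1(y)\ge\dots\ge\sigma_n(y)\ge0$ are the eigenvalues of $f''(y)$.

\subsection{Caps and singular values}
For $y\in B_2$ and $|u|\le4\varrho_0$ set
\[
\phi_y(u)=f(y+u)-f(y)-\nabla f(y)\cdot u,\qquad N_y(u)=\sum_{l=2}^k|(u\cdot\nabla)^lf(y)|.
\]
The type condition and compactness give $N_y(u)\gtrsim|u|^k$. The function $s\mapsto\phi_y(su)$ is nonnegative and increasing on $[0,1]$. Its Taylor polynomial of degree $k$ is therefore bounded there by $\phi_y(u)+C|u|^{k+1}$, and so, up to a constant, are its coefficients. If $\varrho_0$ is small we conclude that
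\begin{equation}\label{phiN}
\phi_y(u)\sim N_y(u)\gtrsim|u|^k.
\end{equation}
Also, if $\varrho_0$ is small, for each $j$ there is a $j$-dimensional subspace on which $N_y(u)\gtrsim|u|^{a_j}$ for all $y\in B_2$.

The next lemma is essentially in \cite{bnw}. We include the proof because we need amplitudes that depend on $\lambda$.

\begin{lemma}\label{cap}
Suppose $\supp w\subset B_1$ and $|\partial^\alpha w|\le C_\alpha\lambda^{|\alpha|/k}$. Then for $y\in B_2$,
\[
\Bigl|\int w(y+u)e(\lambda\phi_y(u))\,du\Bigr|\lesssim\prod_{j=1}^n\min\bigl((\lambda\sigma_j(y))^{-1/2},\lambda^{-1/a_j}\bigr).
\]
If $\operatorname{dist}(y,\supp w)\gtrsim\lambda^{\epsilon-1/k}$, the integral is $O(\lambda^{-A})$ for every $A$.
\end{lemma}

\begin{proof}
Use polar coordinates $u=sv$, $|v|=1$, and define $s_0(v)\lesssim\lambda^{-1/k}$ by $\lambda N_y(s_0v)=1$. By convexity, \eqref{phiN} and Taylor's formula,
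\[\partial_s\phi_y(sv)\gtrsim s^{-1}N_y(sv),\qquad|\partial_s^l\phi_y(sv)|\le C_l s^{-l}N_y(sv).\]
On a dyadic piece $s\sim s_1\ge s_0$ we have $\lambda N_y(sv)\gtrsim(s_1/s_0)^2$. Each integration by parts in $s$ therefore gains a factor $(s_0/s_1)^2(1+s_1\lambda^{1/k})\lesssim s_0/s_1$. This proves the last assertion. It also bounds the integral by $C\int s_0(v)^ndv\sim|\{N_y\le1/\lambda\}|$.

For large $\lambda$ this set lies in the symmetric convex set $\{|u|\le4\varrho_0:\phi_y(\pm u)\le C/\lambda\}$, on which $N_y\lesssim1/\lambda$. Let $l_1\le\dots\le l_n$ be the semiaxes of the John ellipsoid of the latter set. Every $j$-dimensional subspace contains a vector of this ellipsoid of length at least $l_j$. The subspace described after \eqref{phiN} gives $l_j\lesssim\lambda^{-1/a_j}$. The span of the first $j$ eigenvectors of $f''(y)$ gives $l_j\lesssim(\lambda\sigma_j)^{-1/2}$.
\end{proof}

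To count the rational normals at which the Hessian is small we use the following result \cite{yomdin}; see also \cite[Ch.~9]{yc}.

\begin{theoremc}[Yomdin]
Let $F$ be a $C^N$ map from a closed ball in $\R^n$ to $\R^n$, and let $\rho_1\ge\dots\ge\rho_n\ge0$ and $0<\delta\le1$. Let $\Sigma$ be the set where the $j$th largest singular value of $dF$ is at most $\rho_j$ for every $j$. Then $F(\Sigma)$ can be covered by
\[C_{F,N}\sum_{i=0}^n\rho_1\cdots\rho_i\,\delta^{-i-(n-i)/N}\]
balls of radius $\delta$.
\end{theoremc}

By a \emph{$\delta$-class} we mean a nonempty set
\[
\Sigma=\{y\in B_2:\ \rho_j/2<\max(\sigma_j(y),\delta)\le\rho_j,\ 1\le j\le n\},\qquad\rho_j\in\{\delta,2\delta,4\delta,\dots\}.
\]
There are $O(\log^n(2/\delta))$ of them, and they partition $B_2$. Theorem C, with $N$ large, shows that
\begin{equation}\label{entropy}
\nabla f(\Sigma)\text{ is covered by }O\Bigl(\delta^{-\epsilon}\prod_{j=1}^n\frac{\rho_j}\delta\Bigr)\text{ balls of radius }\delta.
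\end{equation}

\begin{proposition}\label{poisson}
If $w$ is as in Lemma \ref{cap} and $1\le M\le R$, then
\[\cS(M,w)\lesssim t^{n/2}+M^\epsilon\sum_{r=0}^{n-1}t^{r/2}\lambda^{-\nu_r}.\]
\end{proposition}

\begin{proof}
By Poisson summation in $x$, it suffices to estimate, for each $m\sim M$,
\begin{equation}\label{dual}
\sum_{h\in\Z^n}\Bigl|\int w(y)\,e\bigl(mR(f(y)-y\cdot h/m)\bigr)dy\Bigr|.
\end{equation}
Since $\nabla f$ is injective, $\nabla f(B_2)$ is a neighborhood of $\nabla f(\overline{B_1})$. The terms with $h/m\notin\nabla f(B_2)$ thus total $O(\lambda^{-A})$, by integration by parts. For the others write $h/m=\nabla f(y_h)$.

Fix a $(1/M)$-class $\Sigma$, and let $r$ be the number of $j$ with $\rho_j>1/M$. By \eqref{entropy}, there are $O(M^\epsilon\prod_{j\le r}M\rho_j)$ points $y_h$ in $\Sigma$. By Lemma \ref{cap}, they contribute to \eqref{dual} at most
\begin{equation}\label{class}
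CM^\epsilon\prod_{j\le r}(t\rho_j)^{1/2}\prod_{j>r}\lambda^{-1/a_j}.
\end{equation}
This suffices for the classes with $r<n$. It also suffices for those with $r=n$ and $\rho_n\le M^{-1/2}$, since then $\rho_n^{1/2}$ absorbs both $M^\epsilon$ and the number of classes.

Finally let $\rho_n>M^{-1/2}$. If $y_h\in\Sigma$, then $f''\sim f''(y_h)$ as quadratic forms on the ball of radius $c\rho_n$ about $y_h$. The image of this ball under $\nabla f$ contains the ball of radius $c'/M$ about $h/m$. These small balls are disjoint, and they lie in the image of a bounded set on which $\det f''\lesssim\prod\rho_j$. So there are $O(\prod M\rho_j)$ of them, and \eqref{class} holds without the factor $M^\epsilon$. Summing over the dyadic numbers $\rho_j\lesssim1$ gives $O(t^{n/2})$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm1}}]
Take $M_0=R^\theta$ in \eqref{reduce}. The terms $t^{n/2}$ sum to $O(R^{-n(1-\theta)/2})=O(R^{-\theta})$. For $M=R^s$ we have $t^{r/2}\lambda^{-\nu_r}=R^{-L_r(s)}$, where
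\[L_r(s)=\tfrac r2(1-s)+(1+s)\nu_r.\]
Since every $a_j(p)\ge2$, we have $L_r(0)\ge\nu_0\ge\theta$. Also $L_r(\theta)>\theta$, by \eqref{cond} if $r\ge1$ and trivially if $r=0$. Hence $R^{-L_r(s)}\le R^{-\theta}M^{-c}$ for $0\le s\le\theta$, with $c>0$. We take $\epsilon<c$ and sum in $M$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}}]
Take $\theta=\min(\frac nk,\frac n{n+2})$. Then $(1-\theta)/2\ge\theta/n$ and $\nu_r\ge(n-r)/k\ge(n-r)\theta/n$, so the hypotheses of Thm.~\ref{thm1} hold.
\end{proof}

\section{Sharpness}

Both of the following examples are classical.

\begin{proposition}\label{sharp}
(a) For the unit ball in $\R^d$, $d\ge3$, $\cE(R)$ is not $o(R^{d-2})$.

(b) Let $a_1\le\dots\le a_n$ be positive even integers with $\nu=\sum1/a_j\le1$, and let
\[\Omega=\{x_1^{a_1}+\dots+x_n^{a_n}+x_d^2\le1\}.\]
Then $a_j(p)\le a_j$ for all $p$ and $j$, and $\cE(R)\gtrsim R^{d-1-\nu}$ for all large integers $R$.
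\end{proposition}

\begin{proof}
(a) The $\sim R^d$ points of $\Z^d$ with $R\le|x|\le2R$ lie on $O(R^2)$ spheres about the origin. So the counting function has a jump of size $\gtrsim R^{d-2}$ in $[R,2R]$.

(b) The span of $e_1,\dots,e_j,e_d$ meets each tangent space in dimension at least $j$. Along a line with direction in this span, the defining polynomial is nonconstant and has degree at most $a_j$. Thus $a_j(p)\le a_j$. Next let $\cE_z(R)=\#(R(\Omega+z)\cap\Z^d)-R^d\vol\Omega$. For integers $R$,
\[
\int_{[0,1]^d}\cE_z(R)e(Rz_d)\,dz=\int_{R\Omega}e(-x_d)\,dx=cR^d\int_{-1}^1(1-s^2)^\nu e(-Rs)\,ds.
\]
By the asymptotics of Bessel functions this equals $R^{d-1-\nu}(c'\sin(\pi\nu/2)+o(1))$, with $c'\ne0$.
\end{proof}

Part (a) shows that \eqref{main} is optimal for $k\le d-1$. Part (b), with all $a_j=k$, shows that it is optimal for $k\ge d-1$. Part (b) also shows that the restriction $\theta\le\nu_0$ in Thm.~\ref{thm1} is necessary. The supremum over translations is not the reason for these lower bounds. Whenever the matching upper bound holds in (b), dominated convergence shows that $\cE_z(R)$ is not $o(R^{d-1-\nu})$ for a set of $z$ of positive measure.

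\section{The set where the Hessian has low rank}

We need two facts about the functions $\sigma_j$. The first gives the scale on which they are essentially constant.

\begin{lemma}\label{glaeser}
On $B_3$ we have $|f'''[u,u,u']|\lesssim f''[u,u]^{1/2}|u||u'|$. The functions $f''[v,v]^{1/2}$, $|v|=1$, and $\sigma_j^{1/2}$ are uniformly Lipschitz there.
\end{lemma}

\begin{proof}
Apply Glaeser's inequality $|\nabla G|\lesssim G^{1/2}$ \cite{glaeser} to $G=f''[v,v]$, which is nonnegative and bounded in $C^2$ on $B_6$. The assertion about $\sigma_j^{1/2}$ follows by the minimax principle.
\end{proof}

The second says that the Hessian can be close to a matrix of low rank only on a small set.

\begin{lemma}\label{measure}
For $1\le q\le n$ and $0<\delta\le1$,
\[|\{y\in B_2:\sigma_q(y)\le\delta\}|\lesssim\delta^{\frac{n-q+1}{k-1}-\epsilon}.\]
\end{lemma}

\begin{proof}
It suffices to treat one $\delta$-class $\Sigma$ with $\rho_q=\dots=\rho_n=\delta$. Let $\Sigma'$ be the part of $\Sigma$ that $\nabla f$ maps into one of the balls in \eqref{entropy}. By convexity and \eqref{phiN},
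\[(\nabla f(y+u)-\nabla f(y))\cdot u\ge\phi_y(u)\gtrsim|u|^k.\]
So $\Sigma'$ has diameter $\lesssim s:=\delta^{1/(k-1)}$. The map $y\mapsto\nabla f(y)+(\delta/s)y$ is injective, being the gradient of a strictly convex function, and it sends $\Sigma'$ into a ball of radius $C\delta$. Its Jacobian on $\Sigma'$ is
\[\prod_j(\sigma_j+\delta/s)\gtrsim s^{-(n-q+1)}\prod_j\rho_j.\]
Hence $|\Sigma'|\lesssim s^{n-q+1}\prod_j(\delta/\rho_j)$. Now multiply by the number of balls.
\end{proof}

\section{Decomposition for bodies of small type}

\subsection{Notation and preliminary reductions}
We turn to the proof of Thm.~\ref{thm3}. By Thm.~\ref{thm2} we may assume $k\le d$. There are two cases, and in each we fix an index $q$ and an integer $\kappa\ge k$:
\[
\begin{array}{llll}
\text{Case 1:}&n\ge9,&q=6,&\kappa=n-5;\\
\text{Case 2:}&n\ge27,&q=11,&\kappa=n+1.
\end{array}
\]
Put $\beta=(n-q+1)/(\kappa-1)$. Then $\beta>1$ in Case 1, and $\beta\ge\frac{17}{27}>\frac58$ in Case 2.

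We use \eqref{reduce} with $M_0=R$. Since $\nu_r\ge(n-r)/k$, Prop.~\ref{poisson} gives
\[\cS(M,w)\lesssim t^{n/2}+M^{n\epsilon}(MR)^{-n/k}.\]
The sum of this over dyadic $M\le R^{1-2/n}$ is $O(R^{-1}+R^{-n/k})$. Thus Thm.~\ref{thm3} will follow from
\begin{equation}\label{goal}
\cS(M,w)\lesssim tR^{-1}+R^{-11/10},\qquad R^{1-2/n}<M\le R.
\end{equation}
In this range $t\ge R^{-2/n}$ and $R^{2-2/n}\le\lambda\le R^2$.

Set $\rho_*=\lambda^{2\epsilon-2/\kappa}$. By Lemma \ref{glaeser}, the function $(\sigma_q+\rho_*)^{1/2}$ is uniformly Lipschitz. We can therefore cover $\supp w$ by boundedly overlapping balls $\bB$, with centers $y_\bB$ and radii $c(\sigma_q(y_\bB)+\rho_*)^{1/2}$, where $c$ is small. We write $w=\sum w_\bB$, where $w_\bB$ is supported in $\bB$ and is smooth at the scale of $\bB$ (see \cite[\S1.4]{hormander}).

Let $w_*$ be the sum of those $w_\bB$ with $\sigma_q(y_\bB)\le\rho_*$. Then $|\partial^\alpha w_*|\lesssim\rho_*^{-|\alpha|/2}\le\lambda^{|\alpha|/k}$, so the proof of Prop.~\ref{poisson} applies to $w_*$. By the last part of Lemma \ref{cap}, only points $y_h$ within distance $\rho_*^{1/2}$ of $\supp w_*$ matter, and at these $\sigma_q\lesssim\rho_*$. In \eqref{class}, every factor with $j\ge q$ is then $O(\lambda^{\epsilon-1/\kappa})$, and those with $j<q$ are bounded. Hence
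\begin{equation}\label{core}
\cS(M,w_*)\lesssim\lambda^{C\epsilon-(n-q+1)/\kappa}\lesssim R^{-11/10}.
\end{equation}
Here we used that $(2-\frac2n)(n-q+1)/\kappa$ is at least $\frac{16}9$ in Case 1 and at least $\frac{52}{27}\cdot\frac{17}{28}>1.16$ in Case 2.

\subsection{The main estimate}
The remaining balls are treated with the following third derivative test, which is proved in \S6.

\begin{proposition}\label{mainprop}
Let $r\ge6$. Let $g$ be smooth on $[-1,1]^r$ with $g''\ge cI$, and let $W$ be smooth and supported in $[-\frac12,\frac12]^r\times[\frac12,2]$. Let $T\ge1$, and let $A$ be a positive definite matrix with eigenvalues $T^{1/2}/b_j$, where
\[1\gtrsim b_1\ge\dots\ge b_r>0,\qquad M\gtrsim T^{1/3}+T^{1/2}b_1.\]
Then for every $x_0\in\R^r$ and every real affine function $\ell$,
\begin{multline*}
\Bigl|\sum_{x\in\Z^r+x_0}\ \sum_{m\in\Z}W\Bigl(A^{-1}x,\frac mM\Bigr)e\Bigl(T\frac mMg(A^{-1}x)+m\ell(x)\Bigr)\Bigr|\\
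\lesssim M\det A\cdot T^{-1/2}\prod_{j=1}^{r-3}(b_j+T^{-1/6}).
\end{multline*}
The constant depends only on $r$, $c$, the constants in the hypotheses, and bounds for finitely many derivatives of $g$ and $W$.
\end{proposition}

\subsection{Finer decomposition}
Fix a ball $\bB$ with $\rho:=\sigma_q(y_\bB)>\rho_*$, and write $\sigma_j=\sigma_j(y_\bB)$. Fix also $r$ with $6\le r\le q$.

The principal $r\times r$ minors of $f''(y_\bB)$ have sum at least $\sigma_1\cdots\sigma_r$. So some principal submatrix $Q$, with index set $I$, has $\det Q\gtrsim\sigma_1\cdots\sigma_r$. By interlacing, the $j$th eigenvalue of $Q$ is at most $\sigma_j$, and therefore it is $\sim\sigma_j$. By Lemma \ref{glaeser}, the same submatrix of $f''(y)$ is comparable to $Q$, as a quadratic form, for all $y\in2\bB$.

We freeze the variables with indices outside $I$. Let $\eta=c_1\sigma_r\rho$ with $c_1$ small. With a smooth partition of unity, cut each slice of $w_\bB$ into pieces supported in parallelepipeds
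\[y_1+\eta^{1/2}Q^{-1/2}v,\qquad v\in[-\tfrac12,\tfrac12]^r.\]
These have diameter $\lesssim(c_1\rho)^{1/2}$, so their doubles lie in $2\bB$, and the amplitudes are uniformly smooth in $v$. On each of them put $g(v)=\eta^{-1}\phi_{y_1}(\eta^{1/2}Q^{-1/2}v)$. Then $g''\sim I$.

The higher derivatives of $g$ are also bounded. Indeed, let $u,u'$ be the images of unit vectors under $\eta^{1/2}Q^{-1/2}$. Then $|u|,|u'|\lesssim\rho^{1/2}$ and $f''[u,u]\lesssim\eta$. Since $\rho^2\lesssim\eta$, Lemma \ref{glaeser} gives $|f'''[u,u,u']|\lesssim\eta^{1/2}\rho\lesssim\eta$. Derivatives of $f$ of order four or more along such vectors are $O(\rho^2)=O(\eta)$.

On each piece our sum has the form in Prop.~\ref{mainprop}, with
\[A=R\eta^{1/2}Q^{-1/2},\qquad T=\lambda\eta,\qquad b_j\sim(t\sigma_j)^{1/2}.\]
Here $T\gtrsim\lambda\rho_*^2\ge\lambda^{4\epsilon}$, since $\kappa\ge4$. Also $T^{1/3}\lesssim(MR)^{1/3}\le M$ and $T^{1/2}b_1\sim M(\eta\sigma_1)^{1/2}\lesssim M$. So the hypotheses hold. Since $R\rho^{1/2}\ge1$, the sum of $\det A$ over all slices and pieces is $O(R^n|\bB|)$. We conclude that
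\begin{equation}\label{ball}
\cS(M,w_\bB)\lesssim|\bB|\,T^{-1/2}\prod_{j=1}^{r-3}\bigl((t\sigma_j)^{1/2}+T^{-1/6}\bigr),\qquad T\sim tR^2\sigma_r\rho.
\end{equation}

\subsection{Summation}
By Lemma \ref{measure}, the balls on which $\sigma_q\sim\rho$ have total measure $O(\rho^{\beta-\epsilon})$. We sum over dyadic $\rho$ with $\rho_*\lesssim\rho\lesssim1$.

\smallskip
{\bf Case 1.} Take $r=6$. Then \eqref{ball} gives
\[\cS(M,w_\bB)\lesssim|\bB|\Bigl(\frac t{R\rho}+\frac1{\lambda\rho^2}\Bigr).\]
Since $\beta>1$, the first terms sum to $O(t/R)$. The second terms sum to $O(\lambda^{-1}\rho_*^{\beta-2-\epsilon})$. Now
\[\frac2\kappa(2-\beta)=\frac{2(\kappa-2)}{\kappa(\kappa-1)}\le\frac13\qquad(\kappa\ge4),\]
and $\lambda\ge R^{16/9}$. So this sum is $O(\lambda^{-2/3+\epsilon})=O(R^{-11/10})$.

\smallskip
{\bf Case 2.} Here $t\ge R^{-2/27}$ and $\rho\ge R^{-1/7}$, so that $(t\rho)^3T\gtrsim t^4\rho^5R^2\ge1$. The terms $T^{-1/6}$ in \eqref{ball} may thus be dropped, and
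\[\cS(M,w_\bB)\lesssim|\bB|\,\frac tR\,(\sigma_r\rho)^{-1/2}\prod_{j=1}^{r-3}\sigma_j^{1/2}.\]
If $\sigma_6\ge\rho^{1/4}$ we take $r=6$, and then $(\sigma_6\rho)^{-1/2}\le\rho^{-5/8}$. Otherwise we take $r=11$, and then $\rho^{-1}(\sigma_6\sigma_7\sigma_8)^{1/2}\le\rho^{-5/8}$. Either way,
\[\cS(M,w_\bB)\lesssim|\bB|\,tR^{-1}\rho^{-5/8}.\]
Since $\beta>5/8$, the sum is $O(t/R)$.

\smallskip
Together with \eqref{core}, this proves \eqref{goal}. It remains to prove Prop.~\ref{mainprop}.

\section{Proof of Proposition \ref{mainprop}}

\subsection{Symplectic lattices}
Let $D=r+1\ge7$ and $U=[-1,1]^r\times[\frac14,\frac94]$. For $u=(v,\tau)\in U$, the Hessian of $\tau g(v)$ is
\[X(u)=\begin{bmatrix}\tau g''(v)&\nabla g(v)\\ \nabla g(v)^t&0\end{bmatrix}.\]
Write $\R^{2D}=E^-\oplus E^+$, with points $(z,\zeta)$ and the standard symplectic form. For $K>0$ and symmetric $Y$ put
\[\sa_K(z,\zeta)=(z/K,K\zeta),\qquad\su_Y(z,\zeta)=(z,\zeta+Yz).\]
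Then $\sa_K\su_Y=\su_{K^2Y}\sa_K$.

A \emph{symplectic lattice} $\Delta$ is the image of $\Z^{2D}$ under a linear symplectic map. Let $\mu_1\le\dots\le\mu_{2D}$ be its successive minima, and set
\[\alpha_i=(\mu_1\cdots\mu_i)^{-1},\qquad\alpha_0=1,\qquad\alpha=\alpha_D.\]
The lattice is isometric to its dual, so $\mu_i\mu_{2D+1-i}\sim1$ by Mahler's theorem \cite[Ch.~VIII]{cassels}. In particular $\mu_D\lesssim1\lesssim\mu_{D+1}$, $\alpha_{D+1}\sim\alpha_{D-1}$, and $\alpha_i\lesssim\alpha$ for all $i$. A ball of radius $s$ about the origin contains $\sim\prod(1+s/\mu_i)$ lattice points. Hence
\begin{equation}\label{count}
\alpha(\Delta)\sim\#\{\xi\in\Delta:|\xi|\le1\}\sim\sum_{\xi\in\Delta}(1+|\xi|)^{-2D-1}.
\end{equation}

For a cube $J\subset U$ with side $s$ and center $u_J$, write
\[Y_J(u)=\frac{X(u)-X(u_J)}s.\]
These matrices are uniformly bounded for $u\in J$. We denote the mean over $J$ by $\mathbb E_J$.

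\subsection{The estimate for one subspace}

\begin{lemma}\label{onevec}
Let $\bv$ be the exterior product of a basis of an isotropic subspace $V$ of dimension $i$, $1\le i\le D$. Then for $K\ge1$,
\[\mathbb E_J\,|\sa_K\su_{Y_J(u)}\bv|^{-1/2}\lesssim K^{\gamma_i}|\bv|^{-1/2},\qquad\gamma_i=\max(\tfrac i2-3,\,0).\]
\end{lemma}

\begin{proof}
Rescale $J$ to $[-\frac12,\frac12]^D$, keeping the names $(v,\tau)$ for the variables. Then $Y=Y_J$ has the form $Y(v,0)+\tau P(v)$, where $P=\operatorname{diag}(g'',0)$ with $g''$ evaluated at the corresponding point of $J$. Thus $Pe_D=0$ and $P\sim I$ on $e_D^\perp$.

Assume $|\bv|=1$, and let $\bw=\su_Y\bv$, so that $|\bw|\sim1$. Let $\bw_j$ be the component of $\bw$ in $\bigwedge^{i-j}E^-\otimes\bigwedge^jE^+$. Note that $\bw_0=\bv_0$ is constant. With $\Lambda=K^2$ we have $|\sa_K\bw|\sim K^{-i}F$, where $F=\sum_j\Lambda^j|\bw_j|$. We must show that
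\begin{equation}\label{F}
\iint F^{-1/2}\,d\tau\,dv\lesssim\Lambda^{-\min(3/2,\,i/4)}.
\end{equation}

Let $\mathfrak n$ be the derivation of the exterior algebra that extends $(z,\zeta)\mapsto(0,Pz)$. Then $\partial_\tau^p\bw_{j+p}=\mathfrak n^p\bw_j$. Put $p_j=\max(i-j-1,0)$. We claim that
\begin{equation}\label{rank}
\max_j|\mathfrak n^{p_j}\bw_j|\ge c_0>0.
\end{equation}
By compactness in $\bw$ and $P$, it suffices to show that $\mathfrak n^{p_j}\bw_j\ne0$ for the largest $j$ with $\bw_j\ne0$. Let $V^-$ be the intersection of $\su_YV$ with $E^-$, and let $V^+$ be its projection to $E^+$. These have dimensions $i-j$ and $j$, and $\bw_j$ is the product of bases of $V^-$ and $V^+$. Hence $\mathfrak n^p\bw_j\ne0$ as long as $p$ does not exceed the rank of the map $V^-\to E^+/V^+$ induced by $P$. By isotropy, $\langle z,\zeta\rangle=0$ for $z\in V^-$ and $\zeta\in V^+$. So this rank is at least that of the quadratic form $P$ on $V^-$, which is at least $i-j-1$. This proves \eqref{rank}.

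Fix $v$ and $j$, write $p=p_j$, and consider the set of $\tau$ where $|\mathfrak n^p\bw_j|\ge c_0$. On this set $F\gtrsim\Lambda^j(1+\Lambda^p|\bw_{j+p}|)$. The components of $\bw$ are polynomials in $\tau$ of bounded degree. If $p\ge1$, van der Corput's sublevel set estimate therefore shows that the part of this set where $|\bw_{j+p}|\le\delta$ has measure $O(\delta^{1/p})$. The integral of $F^{-1/2}$ over the set is thus at most a constant times
\[
\Lambda^{-j/2}\int_0^1(1+\Lambda^ps^p)^{-1/2}ds\lesssim
\begin{cases}\Lambda^{-(j+p)/2}&p=0,1,\\ \Lambda^{-(j+2)/2}\log(2\Lambda)&p=2,\\ \Lambda^{-(j+2)/2}&p\ge3.\end{cases}
\]
Since $j+p\ge i-1$, this is sufficient for \eqref{F} except when $j=0$ and either $i=1$ or $i\ge5$.

These exceptional cases arise only if $|\bv_0|\gtrsim1$, which we now assume. Then $V$ is the graph of a bounded linear map $Z_0:V_0\to E^+$, where $V_0\subset E^-$ has dimension $i$. The space $\su_YV$ is the graph of $Z=Z_0+Y|_{V_0}$, and $|\bw_j|\sim\|\bigwedge^jZ\|$.

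\smallskip
{\em The case $i=1$.} Let $x=(x',x_D)$ be a unit vector in $V_0$, so that $F\gtrsim\Lambda|Zx|$. The derivative of $\langle Zx,e_D\rangle$ in the $v$-direction $x'$ is $g''[x',x']$. The $v_1$-derivative of $\langle Zx,e_1\rangle$ is $x_Dg''_{11}+O(|x'|)$. According to the size of $x'$, one of these is bounded away from zero on the whole cube. So the integral in \eqref{F} is $O(\Lambda^{-1/2})$.

\smallskip
{\em The case $i\ge5$.} The space $V_0\cap e_D^\perp$ has dimension at least $4$. Fix a unit vector $x$ in it, and set $G(v)=\langle Zx,e_D\rangle$. This does not depend on $\tau$, and its derivative in the $v$-direction $x$ is $g''[x,x]\gtrsim1$. Hence $\int|G|^{-1/2}dv\lesssim1$.

For fixed $v$, choose orthonormal vectors $x_1,x_2,x_3\in V_0\cap e_D^\perp$ with $\langle Px,x_a\rangle=0$. Consider the $4\times4$ matrix obtained by applying $Z$ to $x_1,x_2,x_3,x$ and pairing the results with $x_1,x_2,x_3,e_D$. Its last row and last column do not depend on $\tau$. Its determinant is therefore a cubic polynomial in $\tau$, with leading coefficient $G\det\langle Px_a,x_b\rangle$, which has size $\sim|G|$. Since $F\gtrsim\Lambda^4\|\bigwedge^4Z\|$,
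\[|\{\tau:F\le\mu\}|\lesssim\Lambda^{-1}\Bigl(\frac\mu{\Lambda|G|}\Bigr)^{1/3}.\]
Moreover $F\gtrsim\Lambda|G|$. Summing over dyadic $\mu\gtrsim\Lambda|G|$ gives
\[\int F^{-1/2}d\tau\lesssim\Lambda^{-3/2}|G|^{-1/2},\]
and \eqref{F} follows on integrating in $v$.
\end{proof}

\subsection{The estimate for a lattice}
We pass from subspaces to lattices by a system of inequalities of the kind introduced in \cite{emm}. The use of strictly concave exponents to avoid any loss follows \cite{bghm}.

\begin{lemma}\label{average}
For every symplectic lattice $\Delta$, every cube $J\subset U$ and every $K\ge1$,
\[\mathbb E_J\,\alpha(\sa_K\su_{Y_J(u)}\Delta)^{1/2}\lesssim K^{D/2-3}\alpha(\Delta)^{1/2}.\]
\end{lemma}

\begin{proof}
Subdivide $J$ repeatedly into $4^D$ equal cubes. Let $J_l$ be the cube of generation $l$ that contains $u$, and let $u_l$ be its center. Put $\Delta_l=\sa_{2^l}\su_{Y_J(u_l)}\Delta$. This lattice is constant on $J_l$, and
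\begin{equation}\label{flow}
\Delta_N=\sa_{2^{N-l}}\su_{Y_{J_l}(u_N)}\Delta_l,\qquad l\le N.
\end{equation}
In particular, $\Delta_{l+1}$ is obtained from $\Delta_l$ by a map which, together with its inverse, has norm at most a constant $C_0$. Replacing $u_N$ by $u$ in \eqref{flow} also changes the map by a bounded factor. So it suffices to estimate $\mathcal A_D(N)$, where
\[\mathcal A_i(l)=\mathbb E_J\,\alpha_i(\Delta_l)^{1/2}.\]

Fix $1\le i\le D$ and a large constant $C_1>C_0^2$. Say that $l$ is a \emph{gap} if $\mu_{i+1}(\Delta_l)>C_1\mu_i(\Delta_l)$. If $l$ or $l-1$ is not a gap, then
\begin{equation}\label{nogap}
\alpha_i(\Delta_l)^2\lesssim\alpha_{i-1}(\Delta_l)\alpha_{i+1}(\Delta_l).
\end{equation}
If $l$ is a gap, the vectors of $\Delta_l$ of length at most $\mu_i$ span a subspace $V_l$ of dimension $i$, which contains all lattice vectors shorter than $\mu_{i+1}$. This subspace is isotropic, because the symplectic form takes integer values on $\Delta_l$ and $\mu_i^2\le\mu_D\mu_{D+1}/C_1<1$. Let $\bv_l$ be the exterior product of a basis of $\Delta_l\cap V_l$. By Minkowski's second theorem, $|\bv_l|^{-1}\sim\alpha_i(\Delta_l)$. If $l$ and $l+1$ are both gaps, then since $C_1>C_0^2$ the map from $\Delta_l$ to $\Delta_{l+1}$ takes $V_l$ to $V_{l+1}$, and hence $\bv_l$ to $\pm\bv_{l+1}$.

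Let $\Gamma_l$ be the set of $u$ for which $l$ is a gap and either $l=0$ or $l-1$ is not a gap. It is a union of cubes of generation $l$. If $N$ is a gap, we go back to the start of the run of consecutive gaps that ends at $N$. This gives, at every $u$,
\[
\alpha_i(\Delta_N)^{1/2}\lesssim(\alpha_{i-1}\alpha_{i+1})(\Delta_N)^{1/4}+\sum_{l=0}^N\mathbf 1_{\Gamma_l}\,\bigl|\sa_{2^{N-l}}\su_{Y_{J_l}(u)}\bv_l\bigr|^{-1/2}.
\]
Apply Lemma \ref{onevec} on each cube of $\Gamma_l$. Then use \eqref{nogap} for $l\ge1$, and the Cauchy--Schwarz inequality. We obtain
\begin{equation}\label{system}
\mathcal A_i(N)\lesssim2^{\gamma_iN}\alpha(\Delta)^{1/2}+\sum_{l=0}^N2^{\gamma_i(N-l)}\bigl(\mathcal A_{i-1}(l)\mathcal A_{i+1}(l)\bigr)^{1/2}.
\end{equation}

Set $\tilde\gamma_i=(\frac D2-3)\,i(2D-i)/D^2$. Since $D\ge7$, this sequence is strictly concave. It satisfies $\tilde\gamma_i\ge\gamma_i$ for $i\le D$, $\tilde\gamma_D=\frac D2-3$, and $\tilde\gamma_{D+1}=\tilde\gamma_{D-1}$. For $0\le i\le D+1$ let
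\[\mathcal B_i=\max\Bigl(\alpha(\Delta)^{1/2},\ \max_{l\le N}2^{-\tilde\gamma_il}\mathcal A_i(l)\Bigr).\]
Then $\mathcal B_0\sim\alpha(\Delta)^{1/2}$ and $\mathcal B_{D+1}\sim\mathcal B_{D-1}$. By strict concavity, the sum in \eqref{system} is dominated by a geometric series. Hence $\mathcal B_i^2\lesssim\mathcal B_{i-1}\mathcal B_{i+1}$ for $1\le i\le D$, with a constant independent of $N$. Taking $i=D$ gives $\mathcal B_D\lesssim\mathcal B_{D-1}$. Descending in $i$, we get $\mathcal B_i\lesssim\mathcal B_{i-1}$ for all $1\le i\le D$. Thus $\mathcal B_D\lesssim\alpha(\Delta)^{1/2}$, as required.
\end{proof}

\subsection{Conclusion of the proof}
Let $\mathbf A=\operatorname{diag}(A,M)$, $z=(x,m)$ and $u=\mathbf A^{-1}z$. The Hessian in $z$ of the phase in Prop.~\ref{mainprop} is
\[H(u)=T\mathbf A^{-1}X(u)\mathbf A^{-1}+H_0,\]
where $H_0$ is the constant Hessian of $m\ell(x)$. For $K\ge1$ put $L_K=KT^{-1/2}\mathbf A$, and define the symplectic lattice
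\[\Delta_K(u)=\bigl\{\bigl(L_K^{-1}h,\ L_K(H(u)h-h^*)\bigr):h,h^*\in\Z^D\bigr\}.\]
A direct computation gives
\begin{equation}\label{change}
\Delta_K(u)=\sa_{K/K'}\,\su_{K'^2(X(u)-X(u'))}\,\Delta_{K'}(u').
\end{equation}

\smallskip
{\em Step 1: boxes on which the phase is quadratic.} Let $K_1=T^{1/6}$ and $L=L_{K_1}=T^{-1/3}\mathbf A$. Take a smooth $\chi$ of integral one, supported in $|u|\le\frac18$, and insert
\[1=T^{D/3}\int\chi(T^{1/3}(u-u'))\,du'\]
into the sum. Only $u'\in U$ contribute. For fixed $u'$, expand the phase to second order about $z_1=\mathbf Au'$. The remainder has bounded derivatives as a function of $L^{-1}(z-z_1)$. The resulting sum is therefore
\[\Theta(u')=\sum_z\widetilde W(L^{-1}(z-z_1))\,e(\mathfrak q(z)),\]
where $\mathfrak q$ is a quadratic polynomial with Hessian $H(u')$, and $\widetilde W$ lies in a bounded subset of $C_0^\infty$. In $|\Theta|^2$, write the two variables as $z+h$ and $z$, and apply Poisson summation in $z$. By \eqref{count},
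\[
|\Theta(u')|^2\lesssim\det L\sum_{|L^{-1}h|\lesssim1}\ \sum_{h^*\in\Z^D}\bigl(1+|L(H(u')h-h^*)|\bigr)^{-2D-1}\lesssim\det L\cdot\alpha(\Delta_{K_1}(u')).
\]
So the sum in Prop.~\ref{mainprop} is at most
\begin{equation}\label{step1}
C\det\mathbf A\int_U\Bigl(\frac{\alpha(\Delta_{K_1}(u))}{\det L_{K_1}}\Bigr)^{1/2}du.
\end{equation}

\smallskip
{\em Step 2: passage to a smaller scale.} Choose $K_0$ with $1\le K_0\le K_1$, such that $K_0^2$ is an integer and
\[K_0^{-1}\sim b_{r-3}+T^{-1/6}.\]
Divide $U$ into cubes $J$ of side $K_0^{-2}$. By \eqref{change}, $\Delta_{K_1}(u)=\sa_{K_1/K_0}\su_{Y_J(u)}\Delta_{K_0}(u_J)$. Also $\det L_{K_1}=(K_1/K_0)^D\det L_{K_0}$. By Lemma \ref{average}, the expression \eqref{step1} is at most
\begin{equation}\label{step2}
C\det\mathbf A\cdot\Bigl(\frac{K_0}{K_1}\Bigr)^3\sup_{u\in U}\Bigl(\frac{\alpha(\Delta_{K_0}(u))}{\det L_{K_0}}\Bigr)^{1/2}.
\end{equation}

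\smallskip
{\em Step 3: a direct count.} Write $L_{K_0}=\operatorname{diag}(L',l_D)$. Then $L'$ has eigenvalues $K_0/b_j$, and $l_D=K_0MT^{-1/2}\gtrsim1$ by the hypothesis on $M$. We count the points of $\Delta_{K_0}(u)$ in the unit ball. Write $h=(h',h_D)$ and $h^*=(h^{*\prime},h^*_D)$. There are $O(l_D)$ choices of $h_D$, and $h$ determines $h_D^*$ up to $O(1)$ choices. The other conditions imply
\[|L'^{-1}h'|\le1,\qquad\bigl|K_0^2\tau g''(v)L'^{-1}h'+L'(h_D\vartheta-h^{*\prime})\bigr|\le1,\]
where $\vartheta\in\R^r$ depends only on $u$. Given $h_D$, the vector $h^{*\prime}$ is thus confined to an ellipsoid with semiaxes $CK_0b_j$. Given also $h^{*\prime}$, the vector $h'$ is confined to an ellipsoid with semiaxes $C/(K_0b_j)$. An ellipsoid with semiaxes $l_j$ contains $O(\prod(1+l_j))$ integer points. By \eqref{count},
\[
\frac{\alpha(\Delta_{K_0}(u))}{\det L_{K_0}}\lesssim\prod_{j=1}^r\frac{b_j}{K_0}(1+K_0b_j)\Bigl(1+\frac1{K_0b_j}\Bigr)=\prod_{j=1}^r\Bigl(b_j+\frac1{K_0}\Bigr)^2.
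\]
For the last three values of $j$ we have $b_j+K_0^{-1}\lesssim K_0^{-1}$, and for the others $b_j+K_0^{-1}\lesssim b_j+T^{-1/6}$. Since $K_1^3=T^{1/2}$, inserting this in \eqref{step2} proves Prop.~\ref{mainprop}. This completes the proof of Thm.~\ref{thm3}. \qed

\begin{thebibliography}{99}

\bibitem{bg} V. Bentkus and F. G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. {\bf 80} (1997), 101--125.

\bibitem{bnw} J. Bruna, A. Nagel and S. Wainger, \emph{Convex hypersurfaces and Fourier transforms}, Ann. of Math. {\bf 127} (1988), 333--365.

\bibitem{bghm} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. {\bf 227} (2022), 857--961.

\bibitem{cassels} J. W. S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{cdv} Y. Colin de Verdi\`ere, \emph{Nombre de points entiers dans une famille homoth\'etique de domaines de $\R^n$}, Ann. Sci. \'Ecole Norm. Sup. {\bf 10} (1977), 559--575.

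\bibitem{emm} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. {\bf 147} (1998), 93--141.

\bibitem{glaeser} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier {\bf 13} (1963), 203--210.

\bibitem{gotze} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. {\bf 157} (2004), 195--226.

\bibitem{gpt} A. Greenleaf, M. Pramanik and W. Tang, \emph{Oscillatory integral operators with homogeneous polynomial phases in several variables}, J. Funct. Anal. {\bf 244} (2007), 444--487.

\bibitem{guo12} J. Guo, \emph{On lattice points in large convex bodies}, Acta Arith. {\bf 151} (2012), 83--108.

\bibitem{guo15} \bysame, \emph{Lattice points in rotated convex domains}, Rev. Mat. Iberoam. {\bf 31} (2015), 411--438.

\bibitem{guo17} \bysame, \emph{A note on lattice points in model domains of finite type in $\R^d$}, Arch. Math. {\bf 108} (2017).

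\bibitem{gw} J. Guo and W. Wang, \emph{Lattice points in stretched model domains of finite type in $\R^d$}, arXiv:1710.09050.

\bibitem{hlawka} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern I}, Monatsh. Math. {\bf 54} (1950), 1--36.

\bibitem{hormander} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{iss} A. Iosevich, E. Sawyer and A. Seeger, \emph{Two problems associated with convex finite type domains}, Publ. Mat. {\bf 46} (2002), 153--177.

\bibitem{ikkn} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak, \emph{Lattice points in large regions and related arithmetic functions: recent developments in a very classic topic}, arXiv:math/0410522.

\bibitem{kratzel} E. Kr\"atzel, \emph{Lattice points in three-dimensional convex bodies with points of Gaussian curvature zero at the boundary}, Monatsh. Math. {\bf 137} (2002), 197--211.

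\bibitem{kn} E. Kr\"atzel and W. G. Nowak, \emph{Lattice points in large convex bodies, II}, Acta Arith. {\bf 62} (1992), 285--295.

\bibitem{muller} W. M\"uller, \emph{Lattice points in large convex bodies}, Monatsh. Math. {\bf 128} (1999), 315--330.

\bibitem{peter} M. Peter, \emph{Lattice points in convex bodies with planar points on the boundary}, Monatsh. Math. {\bf 135} (2002), 37--57.

\bibitem{ps} D. H. Phong and E. M. Stein, \emph{Models of degenerate Fourier integral operators and Radon transforms}, Ann. of Math. {\bf 140} (1994), 703--722.

\bibitem{randol} B. Randol, \emph{A lattice-point problem, I, II}, Trans. Amer. Math. Soc. {\bf 121} (1966), 257--268; {\bf 125} (1966), 101--113.

\bibitem{schulz} H. Schulz, \emph{Convex hypersurfaces of finite type and the asymptotics of their Fourier transforms}, Indiana Univ. Math. J. {\bf 40} (1991), 1267--1275.

\bibitem{yomdin} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. {\bf 264} (1983), 495--515.

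\bibitem{yc} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
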